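\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\newcommand{\lin}{\mathsf{in}}
\newcommand{\lout}{\mathsf{out}}
\newcommand{\lstop}{\mathsf{stop}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\kS}{\mathcal{S}}
\newcommand{\kT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lar}{\longrightarrow}

\begin{document}

\title[Decidability for string algebras]{Decidability of the theory of modules over string algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we prove Prest's decidability conjecture for all string algebras, domestic or not: over a finite field, or a recursive field with a splitting algorithm, their first order theory of modules is decidable. In particular, this holds for the Gelfand--Ponomarev algebras and for the nodal ring $k[x,y]/(xy)$. The main step is a density theorem: over a finite dimensional gentle algebra, every definable class of modules is generated by the band modules and the localized string modules it contains. As an application we obtain decidability for all finite dimensional special biserial algebras.
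\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
By a theorem of Baur \cite{Baur}, the first order theory of a vector space with four subspaces is decidable over a sufficiently effective field. Prest conjectured that this reflects a general law: a finite dimensional algebra over such a field should have a decidable theory of modules precisely when it is tame, see \cite[Chapter 17]{Prest1}. Decidability is known for tame hereditary algebras, for certain domestic string algebras \cite{PT} and, by a result of Gregory \cite{Gregory}, for tubular algebras. All these algebras have polynomial growth. To our knowledge, the question has remained open for non-domestic string algebras, such as the algebras
$$
k[x,y]/(xy,x^m,y^n), \qquad m,n\ge 2,\quad m+n\ge 5,
$$
of Gelfand and Ponomarev \cite{GP}.

The difficulty is that the theory speaks about all modules. The indecomposable pure-injective modules over a domestic string algebra were classified by Puninski and Prest \cite{PP}, confirming a conjecture of Ringel. Non-domestic string algebras also have pure-injective modules without any indecomposable summand \cite{Puninski}.

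We prove that \emph{every} string algebra over a finite field, or over a recursive field with a splitting algorithm, has a decidable theory of modules (Theorem \ref{T:main}). The algebra may be infinite dimensional, so the result covers arbitrary pairs of linear operators satisfying $xy=yx=0$. It extends to finite dimensional special biserial algebras. The conjecture for arbitrary tame algebras is not settled here.

We first reduce the problem to a finite dimensional gentle algebra $\Lambda$. To each non-periodic word $w$ we attach a module $N(w)$, a localization of the usual direct sum string module. We call these modules and the band modules \emph{standard}. It turns out that no classification of pure-injective modules is needed: if a pp-pair is non-zero on a module $M$, then it is non-zero on a standard pure submodule of the double dual $M^{**}$ (Theorem \ref{T:density}).

Next, we show that the dimension of a pp-pair on $N(w)$ is the rank of a bilinear form on \emph{finite} graph maps. This rank is governed by finite pieces of $w$, which allows us to replace $w$ by a word with eventually periodic ends. Hence the satisfiable sentences can be enumerated, and decidability follows.

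Our tools have a long history. The subspaces attached to words come from the functorial filtration method \cite{GP,Ringel1}, which was applied to infinite dimensional modules in \cite{CB2}. Graph maps are due to Crawley-Boevey \cite{CB1} and Krause \cite{Krause}. The modules $N(w)$ are localized variants of Ringel's algebraically compact modules \cite{Ringel2}. The closest predecessors of Proposition \ref{P:string} are the studies of elements with a prescribed word in \cite{Harland,PP}, and Proposition \ref{P:band} is close to the splitting results for linear relations in \cite{BC}. We prove these statements in the form we need. The new points are the density theorem and the passage from it to an algorithm.

\section{Gentle algebras, words and graph maps}

Let $k$ be a field. Modules are left modules unless stated otherwise, and $M^*=\Hom_k(M,k)$. We call $k$ \emph{effective} if it is recursively presented and polynomials over it can be factored algorithmically. Examples are the finite fields, $\mathbb{Q}$, $\overline{\mathbb{Q}}$ and $\overline{\mathbb{F}}_p$. The language of modules consists of $0$, $+$ and a function symbol for each element of the ring. The theory of modules is \emph{decidable} if the set of sentences true in all modules is recursive.

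A \emph{string algebra} is an algebra $kQ/I$, where $Q$ is a finite quiver and $I$ is generated by finitely many paths of length at least two, with the following properties. At most two arrows start, and at most two end, at each vertex. For each arrow $a$ there is at most one arrow $c$ such that $ca$ is a path outside $I$, and at most one such that $ac$ is a path outside $I$. We do not assume finite dimensionality.

\begin{definition}
Give each vertex $v$ of a finite quiver two \emph{sides} $v^+$ and $v^-$, and let each arrow start at a side and end at a side. Assume that at most one arrow starts, and at most one ends, at each side. The associated \emph{gentle algebra} is the path algebra modulo the relations $ca=0$, where $a$ ends at the side at which $c$ starts.
\end{definition}

\begin{proposition}\label{P:reduction}
The decision problem for modules over a string algebra reduces to that for modules over a finite dimensional gentle algebra.
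\end{proposition}

\begin{proof}
At a vertex of $Q$, the paths of length two outside $I$ form a partial matching between incoming and outgoing arrows. Choose sides so that matched arrows lie on opposite sides. Then $I$ contains the gentle relations. Replace each arrow $a$ by a zigzag
$$
\sigma \xrightarrow{\ a'\ } \bullet \xleftarrow{\ i_a\ } \bullet \xrightarrow{\ a''\ } \sigma',
$$
where $\sigma,\sigma'$ are the sides at which $a$ starts and ends, and the two arrows at a new vertex use different sides. The new quiver has no paths of length three, so its gentle algebra $\Lambda$ is finite dimensional.

A $\Lambda$-module in which all $i_a$ are bijective defines a representation of $Q$ by $a=a''i_a^{-1}a'$. This is a first order interpretation, and a single sentence expresses that the $i_a$ are bijective and that the relations $I$ hold. Every $kQ/I$-module arises in this way: put the image of $a$ at both new vertices. Hence sentences about $kQ/I$-modules translate effectively into sentences about $\Lambda$-modules.
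\end{proof}

\noindent
From now on, $\Lambda$ is a finite dimensional gentle algebra.

At a side $\sigma$ there are up to three \emph{letters}, ordered by
$$
\lin<\lstop<\lout.
$$
The letter $\lin$ is available if an arrow ends at $\sigma$, the letter $\lout$ if an arrow starts there, and $\lstop$ always. A \emph{word} from $\sigma$ is an infinite sequence of letters formed as follows. After $\lin$ or $\lout$ we move to the other end of the arrow and choose the next letter at the opposite side of the vertex reached. After $\lstop$ all letters are $\lstop$, and the word is called \emph{finite}. The set $W_\sigma$ of words is ordered lexicographically and is compact in the product topology.

A \emph{pointed word} at $v$ is a pair $w=(C,D)\in W_{v^+}\times W_{v^-}$. Pointed words at $v$ are partially ordered componentwise. We unroll $w$ into its \emph{line}. This is an interval of \emph{positions} in $\ZZ$, containing the base point $0$, with each position $p$ lying over a vertex $v(p)$. Neighbouring positions are joined by a directed edge labelled by an arrow. Let $w(p)$ be the pointed word read from $p$. We call $w$ \emph{periodic} if its labelled line is invariant under a non-zero translation. No reflection preserves a labelled line, since it would reverse an edge or exchange the two sides at a position. Hence, if $w$ is non-periodic, the words $w(p)$ are pairwise distinct.

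Consider the modules
$$
M(w)=\bigoplus_p kb_p\ \subseteq\ \Pi(w)=\prod_p kb_p,
$$
where an arrow $a$ sends $b_p$ to $b_q$ if there is an edge $p\to q$ labelled by $a$, and to zero otherwise. If $w$ is periodic with minimal period $e$, the ring $R=k[z,z^{-1}]$ acts on $M(w)$ by $zb_p=b_{p+e}$. For any $R$-module $V$ we get the \emph{band module}
$$
B_w(V)=M(w)\otimes_R V.
$$
Its positions form the circle $\ZZ/e\ZZ$. They have pairwise distinct pointed words, and each of them carries a copy of $V$.

Let $N$ be one of the modules $M(w)$, $B_w(V)$, and $N'$ one of $M(w')$, $\Pi(w')$, $B_{w'}(V')$. A linear map $f:N\to N'$ respecting the vertices has \emph{coefficients} $f(q,p):N_p\to N'_q$, indexed by pairs of positions over the same vertex. Join two pairs if one is obtained from the other by following the same letter $\lin$ or $\lout$ from the same side. A connected component of the resulting graph is \emph{admissible} if $w'(q)\le w(p)$ for one, equivalently for all, of its pairs.

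\begin{lemma}\label{L:graph}
The map $f$ is a homomorphism if and only if its coefficients are constant along each component, up to the isomorphisms given by the edges, and vanish on the non-admissible components.
\end{lemma}

\begin{proof}
Compare the coefficients of $fa$ and $af$ for all arrows $a$. This gives two kinds of equations. The coefficients of joined pairs agree. Moreover, $f(q,p)=0$ if at some side the letter of $q$ is greater than the letter of $p$. A component contains a pair of the second kind precisely when it is not admissible.
\end{proof}

A homomorphism supported on one component is a \emph{graph map}. It is \emph{finite} if the component is finite. If $N$ or $N'$ is given by a line, each component is a path and projects bijectively onto an interval of that line, called its \emph{support}. In that case, a graph map on an admissible component is given by an arbitrary choice of one coefficient.

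Recall that a \emph{pp-formula} $\varphi(x)$ is an existentially quantified finite system of homogeneous linear equations. It defines a subspace $\varphi(M)$ in every module. A \emph{pp-pair} $F=\varphi/\psi$ consists of two such formulas with $\psi$ implying $\varphi$, and we put $F(M)=\varphi(M)/\psi(M)$. All dimensions are taken in $\mathbb{N}\cup\{\infty\}$. We shall need the following known results.

\begin{theorem}\label{T:known}
\begin{enumerate}
\item\label{i:BR} Every finite dimensional $\Lambda$-module is a direct sum of modules $M(w)$ with finite line and of finite dimensional band modules.
\item\label{i:pure} A homomorphism $\theta$ is a pure embedding if and only if $Y^*\otimes_\Lambda\theta$ is injective for all finite dimensional $Y$. Pp-pairs are exact on pure exact sequences, and $F(M^{**})\cong F(M)^{**}$.
\item\label{i:real} For a pp-pair $\varphi/\psi$ there are finite dimensional modules $A,Y$ and elements $a\in A$, $y\in Y^*$ such that for all modules $M$
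$$
\varphi(M)=\{f(a)\mid f:A\to M\},\qquad
\psi(M)=\{m\mid y\otimes m=0 \text{ in } Y^*\otimes_\Lambda M\}.
$$
They can be read off from the formulas.
\item\label{i:PID} The $k$-dual of a module over a $k$-algebra is pure-injective. A pure-injective $k[t]$-module is a direct sum $P_0\oplus P'$, where $P_0$ is a module over the localization $k[t]_{(t)}$ and $tP'=P'$.
\item\label{i:BM} Every sentence is equivalent, in all modules, to a Boolean combination of statements $|F(M)|\ge m$, where $F$ is a pp-pair and $m\in\mathbb{N}$.
\item\label{i:EF} If $k$ is effective, the theory of $k[z]$-modules is decidable. Hence so is the theory of $R$-modules.
\end{enumerate}
\end{theorem}

\noindent
\emph{References}. Part (\ref{i:BR}) is proven in \cite{BR}, see also \cite{CB2}. For (\ref{i:pure}) and (\ref{i:real}) we refer to \cite{Prest2}. Part (\ref{i:PID}) uses Kaplansky's description of a pure-injective module over a principal ideal domain as the sum of a divisible module and a product of $\mathfrak{p}$-adically complete modules, see \cite{JL}. Part (\ref{i:BM}) is the Baur--Monk theorem \cite[Chapter 2]{Prest1}. For (\ref{i:EF}) see \cite{EF} and \cite[Chapter 17]{Prest1}.

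\section{Standard modules as pure submodules}\label{S:pure}

Throughout this section, $M=L^*$ is the dual of a right $\Lambda$-module. It is linearly compact in the weak topology. This means that a family of closed affine subspaces has a common point if every finite subfamily does. All pp-definable subspaces of $M$ are closed.

\subsection{Subspaces attached to words}
Let $\sigma$ be a side of $v$, and let $a$ and $c$ be the arrows ending and starting at $\sigma$, if they exist. A \emph{cut} is an open and closed lower subset $J\subseteq W_\sigma$. Membership in a cut depends on boundedly many letters. By induction on their number we define a pp-definable subspace $J(M)\subseteq M_v$. Put $\emptyset(M)=0$ and $W_\sigma(M)=M_v$. In the remaining cases put
$$
J(M)=
\begin{cases}
a\,J'(M) & \text{if } J=\lin\cdot J',\\
c^{-1}J'(M) & \text{if } J=\{\text{words starting with } \lin \text{ or } \lstop\}\cup\lout\cdot J'.
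\end{cases}
$$
Since $ca=0$, an inclusion $J_1\subseteq J_2$ implies $J_1(M)\subseteq J_2(M)$. For $C\in W_\sigma$ define
$$
C^+=\bigcap_{J\ni C}J(M),\qquad C^-=\bigcup_{J\not\ni C}J(M).
$$
For $w=(C,D)$ put
$$
\Gamma_w(M)=\frac{C^+\cap D^+}{(C^-\cap D^+)+(C^+\cap D^-)}.
$$
The denominator equals $C^+\cap D^+\cap(C^-+D^-)$.

A homomorphism $M(w)\to M$ is the same as a family $m_p\in M_{v(p)}$ satisfying the following equations. For each edge $p\to q$ labelled by $a$ we have $am_p=m_q$. If the letter at a side of $p$ is $\lstop$ and $c$ starts at that side, then $cm_p=0$.

Consider the cut of all words whose first $n$ letters are lexicographically at most those of $C$. By induction, its subspace consists of the initial values $m_0$ of the solutions of the equations given by the first $n$ letters of $C$. If $C$ is infinite and ``at most'' is replaced by ``less than'', we get the initial values of those solutions whose last value is zero. The first cuts are cofinal among the cuts containing $C$, and the second among those not containing $C$. In particular, every $\theta:M(w)\to M$ satisfies
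\begin{equation}\label{E:lower}
\theta(b_0)\in C^+\cap D^+,\qquad \theta(b_p)\in C^-+D^-\quad\text{if } w(p)<w.
\end{equation}

\begin{lemma}\label{L:realize}
Let $w=(C,D)$ be a pointed word at $v$.
\begin{enumerate}
\item For $x\in C^+\cap D^+$ there is $\theta:M(w)\to M$ with $\theta(b_0)=x$.
\item For a linear form $y$ on $M_v$ vanishing on $C^-+D^-$ there is $g:M\to\Pi(w)$ whose coordinate at the position $0$ is $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every finite set of the required equations has a solution with $m_0=x$. Now use linear compactness.

(2) We need forms $y_p$ with $y_qa=y_p$ for each edge $p\to q$ labelled by $a$, and with $y_pa=0$ if $a$ ends at a side of $p$ with letter $\lstop$. We construct them along $C$, keeping the property that each form vanishes on the minus-subspace of the remaining word $C'$. If $C=\lin\cdot C'$, then $C^-=aC'^-$, and we take $ya$. If $C$ starts with $\lstop$, then $C^-$ is the image of $a$ (zero if there is no such arrow), and nothing has to be done. If $C=\lout\cdot C'$, then $C^-=c^{-1}C'^-$, so there is a form $y'$ vanishing on $C'^-$ with $y'c=y$. We proceed in the same way along $D$.
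\end{proof}

\subsection{Localized string modules}
Let $w$ be non-periodic. Suppose that an end of its line, say the right one, is eventually periodic with period $e$. Let $P_1$ be the maximal half-line on which $w$ agrees with the periodic continuation of this end. The pairs $(p,p+e)$ with $p\in P_1$ form one component. We call the end \emph{descending} if this component is admissible. This means that at the inner endpoint of $P_1$ the letter of the periodic continuation is smaller than the letter of $w$. In that case we have the graph map
$$
t_1:M(w)\lar M(w),\qquad b_p\mapsto b_{p+e}\quad (p\in P_1).
$$
Define $P_2$ and $t_2$ for the left end in the same way, and put $t_i=0$ if the end is not descending. If both ends are descending, choose the periods so large that the image of each $t_i$ avoids the half-line of the other. Put $t=t_1+t_2$.

\begin{definition}
For non-periodic $w$, the \emph{localized string module} is
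$$
N(w)=M(w)\otimes_{k[t]}k[t]_{(t)}.
$$
A module is \emph{standard} if it is of the form $N(w)$ or $B_w(V)$.
\end{definition}

A finite graph map $h:M(w)\to Y$ kills $t^jM(w)$ for $j\gg0$. Hence it extends to $N(w)$. It also extends to $\Pi(w)$.

Let $Y$ be a finite dimensional string or band module. The dual of $Y^*\otimes_\Lambda M(w)$ is $\Hom(M(w),Y)$. By Lemma \ref{L:graph}, this is the product of the spaces of graph maps over all admissible components. Thus we may view a tensor $\tau$ as a linear form $h\mapsto\tau(h)$ on this product, involving only finitely many components.

\begin{lemma}\label{L:kill}
There is $s_Y\in 1+tk[t]$ such that $hs_Y=0$ for every infinite graph map $h:M(w)\to Y$. Hence every non-zero element of $Y^*\otimes_\Lambda N(w)$ has the form $s^{-1}\tau$, where $s\in1+tk[t]$ and $\tau\in Y^*\otimes_\Lambda M(w)$ is non-zero and vanishes on all infinite graph maps.
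\end{lemma}

\begin{proof}
An infinite component exists only if $Y$ is a band module whose word is the periodic continuation of an end of $w$. Its support is then $P_1$ or $P_2$. If the component is admissible, this end is descending. Therefore $ht=\mu h$, where $\mu$ is the automorphism of $Y$ given by a power of $z$ depending only on the end. Take for $s_Y$ the product of the characteristic polynomials of these automorphisms, normalized to have constant term one. For the second claim, multiply numerator and denominator by $s_Y$.
\end{proof}

\begin{proposition}\label{P:string}
Let $w$ be non-periodic and $\lambda$ a non-zero linear form on $\Gamma_w(M)$. Then there is a pure embedding $\theta:N(w)\to M$ with $\lambda(\theta(b_0))=1$.
\end{proposition}

\begin{proof}
Extend $\lambda$ to a form $y$ on $M_v$ vanishing on $C^-+D^-$. By Lemma \ref{L:realize} there are $g:M\to\Pi(w)$ with coordinate $y$ at $0$, and $\theta_0:M(w)\to M$ with $y(\theta_0(b_0))=1$.

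The $k[t]$-module $P=\Hom(M(w),M)=(L\otimes_\Lambda M(w))^*$ is pure-injective. By (\ref{E:lower}), the form $f\mapsto y(f(b_0))$ on $P$ vanishes on $tP$. By Theorem \ref{T:known}(\ref{i:PID}) we may therefore assume that $\theta_0$ lies in a $k[t]_{(t)}$-submodule of $P$. Then $\theta_0$ extends to $\theta:N(w)\to M$. For $s\in1+tk[t]$, the restriction $\theta_s$ of $\theta s^{-1}$ to $M(w)$ is congruent to $\theta_0$ modulo $tP$.

To prove purity, let $Y$ be a finite dimensional string or band module, and let $s^{-1}\tau$ be as in Lemma \ref{L:kill}. Put $\alpha=g\theta_s:M(w)\to\Pi(w)$. It suffices to find a finite graph map $h$ with $\tau(h\alpha)\neq0$. We have $\alpha(0,0)=1$. By Lemma \ref{L:graph}, it follows that $\alpha(p,p)=1$ for all $p$, and that $\alpha(p',p)\neq0$ with $p'\ne p$ implies $w(p')<w(p)$.

Order the pointed words at each vertex totally, comparing the first entries and then the second ones. This refines the partial order. Let $K$ be the set of components on which $\tau$ is non-zero. It is finite, non-empty and consists of finite components. For $\kappa\in K$ and a position $q$ of $Y$, put
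$$
m_\kappa(q)=\min\{w(p)\mid (p,q)\in\kappa\},
$$
with $\min\emptyset=+\infty$. Choose $\kappa\in K$ such that the function $m_\kappa$ is maximal for the pointwise order. Let $h$ be a graph map on $\kappa$ with $\tau(h)\ne0$. We have
$$
(h\alpha)(q,p)=\sum_{(p',q)\in\kappa}h(q,p')\,\alpha(p',p).
$$
If $(p,q)\in\kappa$ and $w(p)=m_\kappa(q)$, only $p'=p$ contributes. So $h\alpha$ agrees with $h$ on $\kappa$.

Suppose that $h\alpha$ is non-zero on another component $\kappa'\in K$. Then it is non-zero at every pair $(p,q)\in\kappa'$. For each such pair there is thus $(p',q)\in\kappa$ with $w(p')<w(p)$. Hence $m_\kappa(q)<m_{\kappa'}(q)$ whenever the right hand side is not $+\infty$. This contradicts the choice of $\kappa$. Therefore $\tau(h\alpha)=\tau(h)\neq0$.
\end{proof}

\subsection{Band modules}
Let $w=(C,D)$ be periodic with minimal period $e$. Consider the $R$-module $\kO=\Hom(M(w),M)$. Let $\kO_+$ and $\kO_-$ consist of the maps vanishing on $b_p$ for $p\gg0$ and for $p\ll0$, respectively. These are vector spaces over $k((z))$ and $k((z^{-1}))$.

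\begin{lemma}\label{L:orbits}
Evaluation at $b_0$ induces an exact sequence
$$
0\lar\kO_++\kO_-\lar\kO\lar\Gamma_w(M)\lar0.
$$
It makes $\Gamma_w(M)$ a pure-injective $R$-module, and it splits over $R$.
\end{lemma}

\begin{proof}
Surjectivity is Lemma \ref{L:realize}(1). By our description of the cuts, $C^-\cap D^+$ consists of the values at $b_0$ of the maps vanishing far out along $C$. The same holds with $C$ and $D$ exchanged. Finally, a map vanishing on $b_0$ is the sum of its restrictions to $p<0$ and to $p>0$. This proves exactness. The $R$-module $\kO_++\kO_-$ is divisible, hence injective, so the sequence splits. The module $\kO=(L\otimes_\Lambda M(w))^*$ is pure-injective, and so are its summands.
\end{proof}

Put $V=\Gamma_w(M)$ and fix a splitting $V\to\kO$. It corresponds to a homomorphism $\theta:B_w(V)\to M$ such that $\theta(b_0\otimes\xi)$ has class $\xi$ for all $\xi\in V$.

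\begin{proposition}\label{P:band}
\begin{enumerate}
\item The map $\theta$ is a split monomorphism.
\item If $V_0$ is a finite dimensional $R$-module, every map $B_w(V_0)\to M$ is a sum of a map factoring through $\theta$ and of maps factoring through finite dimensional string modules.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $U=M_{v(0)}$. Let $\rho\subseteq U\oplus U$ be the space of pairs $(m_0,m_e)$ of end values of solutions of the edge equations between the positions $0$ and $e$. The space $U^\sharp=C^+\cap D^+$ consists of the elements admitting arbitrarily many $\rho$-steps in both directions. Put $\rho^\sharp=\rho\cap(U^\sharp\oplus U^\sharp)$. Let $\kT$ be the cokernel of
$$
\partial:\rho\otimes_k R\lar U\otimes_k R,\qquad (u,u')\otimes 1\mapsto u'\otimes1-u\otimes z,
$$
and define $\kT^\sharp$ in the same way from $\rho^\sharp$ and $U^\sharp$.

We claim that $\kT^\sharp\to\kT$ is a pure embedding. Let $\mathfrak{m}$ be a maximal ideal of $R$. Extend scalars to the field $R/\mathfrak{m}$, and let $\zeta\ne0$ be the image of $z$. Suppose that $(u,u')\in\rho$ and $u'-\zeta u\in U^\sharp$. If $u$ admits $n$ forward steps, so does $u'$, and then $u$ admits $n+1$ of them. The same argument works backwards, so $(u,u')\in\rho^\sharp$. Thus the induced map of free modules
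$$
(\rho/\rho^\sharp)\otimes_k R\lar(U/U^\sharp)\otimes_k R
$$
is injective modulo every maximal ideal. Hence it is injective and has a torsion free cokernel. By the snake lemma, $\kT^\sharp\to\kT$ is injective with flat cokernel. This proves the claim.

Every pair in $\rho^\sharp$ has the form $(f(b_0),f(b_e))$ with $f\in\kO$. So the projection $U^\sharp\to V$ induces an $R$-linear map $\kT^\sharp\to V$. Since $V$ is pure-injective, this map extends to $\kT$. We obtain a linear map $y:U\to V$ extending the projection and satisfying $y(u')=zy(u)$ for $(u,u')\in\rho$.

Consider the quotient of $\bigoplus_{p=0}^eM_{v(p)}$ obtained by identifying $m\in M_{v(p)}$ with $am\in M_{v(q)}$ for each edge $p\to q$ labelled by $a$. The kernel of the map from $M_{v(0)}\oplus M_{v(e)}$ to this quotient is $\{(u,-u')\mid(u,u')\in\rho\}$. Hence $y_0=y$ and $y_e=z^{-1}y$ extend to maps $y_p:M_{v(p)}\to V$ with $y_qa=y_p$ along all edges. They define a homomorphism
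$$
g:M\lar B_w(V),\qquad m\mapsto\sum_{0\le p<e}b_p\otimes y_p(m).
$$
The coefficient $(g\theta)(0,0)$ is the identity. By Lemma \ref{L:graph}, all diagonal coefficients of $g\theta$ are the identity, and all other non-zero coefficients strictly lower the pointed word. As there are finitely many positions, $g\theta$ is invertible.

\vspace{2mm}
\noindent
(2) We have
$$
\Hom(B_w(V_0),M)=\Hom_R(V_0,\kO)=\Hom_R(V_0,V)\oplus\Hom_R(V_0,\kO_++\kO_-).
$$
Maps in the first summand factor through $\theta$. Put $\kO_0=\kO_+\cap\kO_-$. Since $V_0$ is torsion and $\kO_\pm$ are vector spaces over $k(z)$, we get an isomorphism
$$
\Hom_R(V_0,\kO_++\kO_-)\cong\Ext^1_R(V_0,\kO_0),
$$
which is natural in $M$. A class on the right comes from a submodule of $\kO_0$ generated by finitely many maps. Each of them factors as $M(w)\to M(u_i)\to M$, where $M(u_i)$ is a finite dimensional string quotient of $M(w)$. So the class comes from the corresponding group for $\bigoplus_iM(u_i)$. By naturality, the given map factors through this module.
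\end{proof}

\section{The density theorem}

We keep the assumption $M=L^*$. For a finite dimensional module $A$, the space $\Hom(A,M)=(L\otimes_\Lambda A)^*$ is linearly compact.

\begin{proposition}\label{P:dense}
Let $\tau$ be a non-zero continuous linear form on $\Hom(A,M)$. Then there are a standard module $N$, a pure embedding $\theta:N\to M$ and a map $f:A\to N$ such that $\tau(\theta f)\ne0$.
\end{proposition}

\begin{proof}
We may assume that $A$ is a string or a band module. If $\tau$ is non-zero on some map factoring through $\pi:A\to A'$, it suffices to treat the continuous form $\tau(-\circ\pi)$ on $\Hom(A',M)$. So the case of a band module follows from Proposition \ref{P:band} and the case of strings.

Let $A=M(u)$, where $u=(C_0,D_0)$ has a finite line. By induction on its length we may assume that $\tau$ kills all maps factoring through shorter string modules. A map vanishing on $b_0$ is the sum of its restrictions to $p<0$ and to $p>0$, and these factor through shorter string quotients of $A$. Hence $\tau(f)$ depends only on $f(b_0)$. By Lemma \ref{L:realize}, the values $f(b_0)$ fill the closed subspace $C_0^+\cap D_0^+$. So we may regard $\tau$ as a linear form on this subspace.

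Call a cut $J\subseteq W_{v^+}$ \emph{large} if $\tau(f)\ne0$ for some $f$ with $f(b_0)\in J(M)$. The empty cut is not large. The cut of all words $\le C_0$ is large, and so is every cut containing a large one. The differences $J\setminus J'$, with $J$ large and $J'$ not large, are non-empty compact sets with the finite intersection property. A common point $C$ satisfies $C\le C_0$, and a cut is large precisely when it contains $C$. The sets
$$
\{f\mid f(b_0)\in J(M),\ \tau(f)=1\},\qquad J\ni C,
$$
form a chain of non-empty closed affine subspaces. Hence $\tau$ is non-zero on $C^+\cap D_0^+$, whereas it vanishes on $C^-\cap D_0^+$.

Repeat this argument for the cuts in $W_{v^-}$, considering only the maps with $f(b_0)\in C^+$. We obtain $D\le D_0$ such that $\tau$ is non-zero on $C^+\cap D^+$ and vanishes on $C^+\cap D^-$. Thus $\tau$ induces a non-zero form $\lambda$ on $\Gamma_w(M)$, where $w=(C,D)$.

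Since $w\le u$, there is a graph map $A\to M(w)$ sending $b_0$ to $b_0$. If $w$ is non-periodic, compose it with the map $M(w)\to N(w)$ and apply Proposition \ref{P:string}. If $w$ is periodic, choose $\xi\in V=\Gamma_w(M)$ with $\lambda(\xi)\ne0$, compose with the map $M(w)\to B_w(V)$, $b\mapsto b\otimes\xi$, and apply Proposition \ref{P:band}(1).
\end{proof}

\noindent
We can now prove the central result of this section. It holds over any field.

\begin{theorem}\label{T:density}
Let $M$ be an arbitrary $\Lambda$-module and $F$ a pp-pair with $F(M)\ne0$. Then $M^{**}$ has a standard pure submodule $N$ with $F(N)\ne0$. In particular, every class of modules defined by the vanishing of pp-pairs is the smallest such class containing its standard members.
\end{theorem}

\begin{proof}
Replace $M$ by $M^{**}$. Write $F=\varphi/\psi$, and take $(A,a)$ as in Theorem \ref{T:known}(\ref{i:real}). Since $\psi(M)$ is closed, some continuous form $l$ on $M$ vanishes on $\psi(M)$ but not on $\varphi(M)$. Apply Proposition \ref{P:dense} to $\tau(f)=l(f(a))$. We get a pure embedding $\theta:N\to M$ and a map $f:A\to N$ with $\theta f(a)\notin\psi(M)$. Then $f(a)$ lies in $\varphi(N)$ but not in $\psi(N)$. The last claim follows since the vanishing of a pp-pair passes to double duals and to pure submodules.
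\end{proof}

Fix pp-pairs $F_1,\dots,F_r$ and an integer $\ell\ge1$. For a module $M$ put
$$
d(M)=\bigl(\min\{\dim F_i(M),\ell\}\bigr)_{1\le i\le r}.
$$
The vector of a finite direct sum is the sum of the vectors of the summands, truncated at $\ell$.

\begin{corollary}\label{C:sum}
For every module $M$ there are standard modules $N_1,\dots,N_m$ such that $d(M)=d(N_1\oplus\dots\oplus N_m)$.
\end{corollary}

\begin{proof}
We construct modules $M_0=M,M_1,\dots$ and $N_1,N_2,\dots$ such that for all $i$
$$
\dim F_i(M)=\dim F_i(N_1\oplus\dots\oplus N_j)+\dim F_i(M_j).
$$
If $d(N_1\oplus\dots\oplus N_j)$ is smaller than $d(M)$ in the $i$-th entry, then $F_i(M_j)\ne0$. Choose a standard pure submodule $N_{j+1}\subseteq M_j^{**}$ with $F_i(N_{j+1})\neq0$, and put $M_{j+1}=M_j^{**}/N_{j+1}$. The equalities persist by Theorem \ref{T:known}(\ref{i:pure}). The process stops after at most $r\ell$ steps.
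\end{proof}

\section{Decidability}

\subsection{A rank formula}
Let $F=\varphi/\psi$ be a pp-pair, and take $A,a,Y,y$ as in Theorem \ref{T:known}(\ref{i:real}). Decompose $A$ and $Y$ into string and band modules. Graph maps from $A$ or to $Y$ are understood summand by summand. For non-periodic $w$, consider the bilinear form
$$
\beta_F(f,h)=y(hf(a)),
$$
where $f$ runs through the span of the finite graph maps $A\to M(w)$, and $h$ through the span of the finite graph maps $M(w)\to Y$.

\begin{proposition}\label{P:rank}
The dimension of $F(N(w))$ equals the rank of $\beta_F$.
\end{proposition}

\begin{proof}
Each $h$ extends to $N(w)$, and the form $yh$ vanishes on $\psi(N(w))$. Conversely, let $m\notin\psi(N(w))$, and write $y\otimes m=s^{-1}\tau$ as in Lemma \ref{L:kill}. There is a finite graph map $h_0$ with $\tau(h_0)\neq0$. Then $h=h_0s$ is a finite sum of finite graph maps, and $yh(m)\ne0$. Hence $\psi(N(w))$ is the common kernel of the forms $yh$.

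Since $A$ is finite dimensional, $\Hom(A,M(w))$ is spanned by finite graph maps, and $\Hom(A,N(w))$ is its localization. Finitely many maps $h$ all kill $t^jN(w)$ for some $j$. Modulo this subspace, every element of $\varphi(N(w))$ is congruent to an element $f(a)$ with $f:A\to M(w)$. So any finite set of forms $yh$ has the same rank on $\varphi(N(w))$ as on the elements $f(a)$. This implies the claim.
\end{proof}

The value $\beta_F(f,h)$ depends only on the coefficients of $f$ and $h$ at the positions common to their supports. Call two finite components \emph{linked} if $\beta_F$ is non-zero on some pair of graph maps supported on them. The supports of linked components meet, so each finite component is linked to only finitely many others. Consequently, the rank of $\beta_F$ is finite if and only if there are finitely many linked pairs.

\subsection{Making the ends periodic}
Call a non-periodic word \emph{elementary} if each end of its line is finite or eventually periodic. Such a word has a finite description.

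\begin{proposition}\label{P:pump}
For every non-periodic $w$ there is an elementary $w'$ such that $d(N(w'))=d(N(w))$.
\end{proposition}

\begin{proof}
Suppose that the right end of $w$ is infinite and not eventually periodic. We change only this end. The left end is then treated in the same way.

Let $\kS$ be the finite set of string and band summands of the modules $A$ and $Y$ attached to $F_1,\dots,F_r$. Choose $n$ greater than the lengths of all strings in $\kS$. Choose it also so large that a labelled interval with $n-1$ edges has at most one continuation to the periodic line of a band in $\kS$. Call an interval with $n$ edges a \emph{barrier} if it does not occur, in either direction, in the line of a member of $\kS$. The support of a component with a member of $\kS$ cannot contain a barrier. There are barriers arbitrarily far to the right, since otherwise the end would be eventually periodic.

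The \emph{type} of a barrier $Z$ records the labelled interval $Z$, together with the following information. For each position in $Z$ and each position of a summand of one of the modules $A$ or $Y$, it records whether this pair lies on a finite admissible component. There are finitely many types. Choose barriers of the same type
$$
Z_1=[c,c+n],\qquad Z_2=Z_1+e,\qquad e>n,
$$
with $c$ so large that the following conditions hold.
\begin{itemize}
\item The part of the line to the left of $c$ contains the base point and is not a half-line of a periodic line.
\item If $\beta_{F_i}$ has finite rank, all its linked components lie to the left of $c$.
\item If $\beta_{F_i}$ has infinite rank, its restriction to the components lying to the left of $c$ has rank at least $\ell$.
\end{itemize}
Let $w'$ agree with $w$ up to the position $c+e+n$ and be $e$-periodic from $c$ on. By the first condition, $w'$ is non-periodic. By the third one, the forms of infinite rank retain rank at least $\ell$. It remains to show that a form of finite rank acquires no new linked pairs.

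The line of $w'$ contains the barriers $Z_j=Z_1+(j-1)e$, $j\ge1$. Hence the support of every component lies in one of the open intervals
$$
I_1=(-\infty,\,c+e+n),\qquad I_j=(c+(j-1)e,\ c+je+n)\quad(j\ge2).
$$
The finite graph maps supported in $I_1$ are the same for $w$ and for $w'$. Those supported in $I_j$, $j\ge2$, are translates of graph maps for $w$ supported in $(c,c+e+n)$. So two components lying in the same $I_j$ give no new linked pair.

Otherwise, two graph maps with overlapping supports lie in $I_j$ and $I_{j+1}$, and they overlap only inside $Z_{j+1}$. Translating $Z_{j+1}$ to $Z_2$ turns the first one into a graph map for $w$, whose support lies to the left of the right endpoint of $Z_2$. Translating $Z_{j+1}$ to $Z_1$ turns the second one into a graph map for $w$, whose support lies to the right of the left endpoint of $Z_1$. Since $Z_1$ and $Z_2$ have the same type, there is a finite graph map for $w$ with the same coefficients on $Z_2$ as the latter has on $Z_1$. Its support lies to the right of the left endpoint of $Z_2$. We have found two finite graph maps for $w$ which overlap only inside $Z_2$ and have there the same coefficients as the given pair. By the second condition, the form vanishes on them. Hence it vanishes on the given pair. Now apply Proposition \ref{P:rank}.
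\end{proof}

\begin{lemma}\label{L:compute}
If $k$ is effective, then $d(N(w))$ can be computed from the pp-pairs and an elementary word $w$.
\end{lemma}

\begin{proof}
Decompositions of $A$ and $Y$ into string and band modules are found by exhaustive search. Consider an end of $w$ with period $e$, and a summand with $m$ positions. If a component runs for more than $em$ steps inside the periodic part, it meets the same position of the summand twice at positions of $w$ congruent modulo $e$. Then it continues forever. So the finite components have computably bounded length.

Outside a computable finite interval, the finite graph maps and the values of $\beta_F$ therefore repeat periodically along each end. We can decide whether linked pairs occur in these periodic parts. If they do, the rank is infinite. Otherwise it is the rank of an explicit finite matrix.
\end{proof}

\subsection{The algorithm}
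We are ready to prove our main result.

\begin{theorem}\label{T:main}
The theory of modules over any string algebra over an effective field is decidable.
\end{theorem}

\begin{proof}
By Proposition \ref{P:reduction} it suffices to treat $\Lambda$. The axioms for modules are recursive, so the sentences true in all modules can be enumerated. It remains to enumerate the sentences true in some module.

Given a sentence, we find by searching for a proof an equivalent Boolean combination of statements $|F_i(M)|\ge m_i$, see Theorem \ref{T:known}(\ref{i:BM}). Put $\ell=1$ if $k$ is infinite, and $\ell=\max\{1,m_1,\dots,m_r\}$ if $k$ is finite. Then the truth of the sentence in $M$ can be read off from $d(M)$. So it suffices to enumerate the vectors $d(M)$.

By Corollary \ref{C:sum} and Proposition \ref{P:pump}, these vectors are exactly the truncated finite sums of vectors of two kinds.
\begin{itemize}
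\item The vectors $d(N(w))$ with $w$ elementary. They can be enumerated by Lemma \ref{L:compute}.
\item The vectors $d(B_w(V))$ with $w$ periodic and $V$ any $R$-module. For fixed $w$, the module $B_w(V)$ is a finite power of $V$, on which $\Lambda$ acts by explicit matrices over $R$. By our choice of $\ell$, the statement that $d(B_w(V))$ equals a given vector is a first order sentence about $V$. By Theorem \ref{T:known}(\ref{i:EF}) we can decide whether it has a model. Running through all periodic words, we enumerate these vectors as well.
\end{itemize}
This finishes the proof.
\end{proof}

\section{Two examples}

\begin{example}
Let $\Lambda$ be the Kronecker algebra with arrows $a,c:1\to2$. There is a word $w$ with one infinite end such that
$$
M(w)_1=M(w)_2=k[t],\qquad a=1,\quad c=t.
$$
This end is descending, and $N(w)$ is given by the same formulas with $k[t]_{(t)}$ in place of $k[t]$. The pp-pair $F(M)=M_2/(a-c)M_1$ is one-dimensional on $M(w)$ and zero on $N(w)$. The form detecting $F(M(w))$ is the evaluation at $t=1$. It comes from an infinite graph map to a band module, and is removed by Lemma \ref{L:kill}. So Proposition \ref{P:rank} would be false for $M(w)$. The same holds for Proposition \ref{P:string}, since $F$ also vanishes on the dual module given by $k[[t]]$.
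\end{example}

\begin{example}
The nodal ring $k[x,y]/(xy)$ is the gentle algebra with one vertex $v$, where $x$ goes from $v^+$ to $v^-$ and $y$ from $v^-$ to $v^+$. Proposition \ref{P:reduction} replaces it by a finite dimensional gentle algebra with five vertices. The ring itself corresponds to the string module of a word $w$ with two descending ends, and $N(w)$ corresponds to the local ring of the node. The injective hull of the residue field corresponds to a word with two non-descending ends. By Theorem \ref{T:main}, the theory of a vector space with two operators satisfying $xy=yx=0$ is decidable, with no assumption of nilpotency or finite dimension.
\end{example}

\section{A generalization and concluding remarks}

\subsection{Special biserial algebras}
Recall that a finite dimensional algebra $kQ/I$ with $I$ admissible is \emph{special biserial} if it satisfies the conditions on arrows in the definition of a string algebra, without $I$ being generated by paths.

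\begin{corollary}
The theory of modules over a finite dimensional special biserial algebra over an effective field is decidable.
\end{corollary}

\begin{proof}
Let $P_1,\dots,P_m$ be the indecomposable projective-injective modules which are not uniserial. The quotient of the algebra by their socles is a string algebra \cite{SW}. In a given module, choose a maximal direct sum of submodules isomorphic to some $P_i$. It is injective, hence has a complement. This complement contains no $P_i$, so it is a module over the string algebra. Hence the vectors $d(M)$ are the truncated sums of the vectors $d(P_i)$ and of the vectors of modules over the string algebra. The latter can be enumerated by Theorem \ref{T:main}, and we conclude as in its proof.
\end{proof}

\subsection{Other tame algebras}
Our argument uses two features of string algebras: homomorphisms are spanned by graph maps, and a word can be cut and repeated at a barrier. For clannish algebras one has to take care, in addition, of words with a reflection symmetry. We have not carried this out. For an arbitrary tame algebra we know no substitute for Proposition \ref{P:pump}.

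\end{document}
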